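# Higher Chow groups over finite fields and the topology of Chow varieties

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k=\bar{\mathbb F}_p$. Parshin's conjecture predicts that the higher $K$-groups of a smooth projective variety over a finite field, or equivalently over $k$, are torsion. Following Geisser [Ge2], we write $P(n)$ for the assertion that $CH_n(X,i)_{\mathbb Q}=0$ for all such $X$ and all $i>0$. In this paper we compare higher Chow groups with a topological invariant of the space of cycles. We prove unconditionally that the two agree in degree one.

For a projective scheme $T$, let $H_*^W(T)$ be its rational weight homology. It records only how the components in a resolution of $T$ meet, and by [Be] it is the rational homology of the Berkovich space of $T$ for the trivial valuation. Let $\mathcal C$ be the Chow monoid of effective $n$-cycles on $X$, with connected components $\mathcal C_\gamma$. Addition of cycles makes
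$$B_*(X,n)=\operatorname*{colim}_{\gamma}H_*^W(\mathcal C_\gamma)$$
a connected graded Hopf algebra. For $i>0$, we let $\Lambda_i(X,n)$ be its space of indecomposables of degree $i$.

**Theorem 1.1.** *Let $X$ be an equidimensional projective scheme over $k$, and let $n\ge0$. There are canonical maps $\lambda_i:CH_n(X,i)_{\mathbb Q}\to\Lambda_i(X,n)$ with the following properties.*

*a) The map $\lambda_1$ is bijective and $\lambda_2$ is surjective. In particular,*
$$CH_n(X,1)_{\mathbb Q}\cong\operatorname*{colim}_\gamma H_1^W(\mathcal C_\gamma).$$

*b) If $P(0)$ holds, then all $\lambda_i$ are bijective.*

Thus the rational $K_1$ of any smooth projective variety over $k$ is determined by the way the strata of its Chow varieties meet. Moreover, Parshin's conjecture is equivalent to $P(0)$ together with the stable rational acyclicity of the Berkovich spaces of Chow varieties (Theorem 5.2).

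The arithmetic input is the case $n=0$, in which the right-hand side vanishes for smooth $X$.

**Theorem 1.2.** *For every smooth projective variety $X$ over $k$ or over a finite field, $CH_0(X,1)$ is torsion.*

We prove this by counting pairs of hyperplane sections of a surface that meet only in rational points. We then apply it to resolutions of Chow varieties. It also follows that $K_1$ is torsion for all surfaces, uniruled threefolds and Fano fourfolds (Corollary 5.3).

These results fall short of Parshin's conjecture. We do not prove $P(0)$ in degrees $i\ge2$, and we do not know in general whether $\Lambda_1(X,n)$ vanishes for smooth $X$ and $n>0$.

Parshin's conjecture is known for curves [Ha], and it follows from the conjectures of Tate and Beilinson [Ge1]. Kahn [Ka] proved it for varieties of abelian type satisfying Tate's conjecture; by [O], these include all abelian varieties. Geisser [Ge2] deduced $P(0)$ from finite dimensionality of motives. For zero-cycles with finite coefficients prime to $p$, the comparison with weight homology is due to Kerz–Saito [KS] and Kelly–Saito [KeS]. Finite coefficients cannot detect uniquely divisible subgroups, and Parshin's conjecture is assumed in order to remove them, for example in [HS]. The stable $\ell$-adic topology of Chow varieties was introduced by Friedlander [Fr], and $\Lambda_*$ is a weight zero version of his Lawson homology.

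## 2. Weight homology

From now on, Chow groups and motives have rational coefficients. Let $DM^{\rm eff}$ be Voevodsky's category of effective motivic complexes over $k$, and put $H_i(M)=\operatorname{Hom}(\mathbb Q[i],M)$. For a presheaf with transfers $\mathcal F$, this is the homology of $\mathcal F(\Delta^\bullet)$.

The inclusion of constant complexes has a left adjoint
$$W=L\pi_0:DM^{\rm eff}\to D(\mathbb Q),$$
with $W(M(U))=\mathbb Q[\pi_0U]$ for smooth $U$; see [ABV, KeS]. Since $k$ is algebraically closed, $W$ is symmetric monoidal. We write $H_i^W(M)$ for the homology of $W(M)$. The unit of the adjunction gives
$$\pi:H_i(M)\to H_i^W(M).$$

A projective scheme $T$ has a proper hypercover $T_\bullet$ by smooth projective schemes [dJ]. Rational motives satisfy descent for such covers [CD, Ke], so $M(T)$ is the total complex of $M(T_\bullet)$. Hence $H_*^W(T):=H_*^W(M(T))$ is the rational homology of the simplicial set $\pi_0(T_\bullet)$. This is the group $H_*^W(T,\mathbb Q(0))$ of [Ge2]. After tensoring with $\mathbb Q_\ell$, it is the weight zero quotient of $H_*(T,\mathbb Q_\ell)$.

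**Lemma 2.1.** *Assume that $CH_0(T,i)=0$ for $0<i\le r$ and all smooth projective $T$. Let $K=(\cdots\to K_1\to K_0)$ be a complex whose terms are summands of direct sums of presheaves $\mathbb Q_{tr}(T)$ with $T$ projective. Then $\pi:H_i(K)\to H_i^W(K)$ is bijective for $i\le r$ and surjective for $i=r+1$.*

*Proof.* The conclusion says that the cone of $R\operatorname{Hom}(\mathbb Q,K)\to W(K)$ has no homology in degrees $\le r+1$. This property is stable under sums, summands, extensions, positive shifts and sequential colimits. By descent, it suffices to check it for $M(T)$ with $T$ smooth and projective.

In that case $CH_0(T)=\mathbb Q[\pi_0T]$, because points of Jacobians over $k$ are torsion. The remaining degrees are covered by the hypothesis. ∎

## 3. Chow varieties

Let $X$ be as in Theorem 1.1, with a fixed projective embedding, and put $Z=z_{equi}(X,n)_{\mathbb Q}$. By the theorem of Suslin and Friedlander–Voevodsky, proved in characteristic $p$ in [Ke, §5.6],
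$$H_i(Z)\cong CH_n(X,i).\tag{1}$$
We resolve $Z$ by powers of $\mathcal C$, using the Eilenberg–MacLane construction.

For $m\ge1$, let $B^m\mathcal C$ be the $m$-fold bar construction. This is the $m$-simplicial scheme $(a_1,\dots,a_m)\mapsto\mathcal C^{a_1\cdots a_m}$. Let $K^{(m)}$ be the reduced total complex of $\mathbb Q_{tr}(B^m\mathcal C)$, shifted down by $m$. The scheme is a point whenever some $a_j=0$, so $K^{(m)}$ is a complex of the kind considered in Lemma 2.1.

**Lemma 3.1.** *The homology presheaves of $K^{(m)}$ are $Z$ in degree $0$, and zero in degrees $0<i<m$.*

*Proof.* Let $S$ be smooth and connected. Let $S^+$ be its normalization in an algebraic closure of $k(S)$, and let $G=\operatorname{Aut}(S^+/S)$. For projective $T$ we have
$$\mathbb Q_{tr}(T)(S)=\mathbb Q[T(S^+)]^G,\qquad Z(S)=\big(\mathcal C(S^+)^{gp}\otimes\mathbb Q\big)^G.$$
The second formula holds because, over a normal base, the Chow point of an effective cycle on the generic fibre extends to a morphism exactly when the closure of the cycle is equidimensional. Both formulas describe sections of qfh-sheaves, so they are compatible with pull-backs and transfers; see [SV1, §§5–6] and [SV2, §4].

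For a commutative monoid $A$, the space $B^mA$ is a $K(A^{gp},m)$. Below degree $2m$, its reduced rational homology is therefore $A^{gp}\otimes\mathbb Q$, placed in degree $m$. Apply this to $A=\mathcal C(S^+)$ and take $G$-invariants, which is exact on discrete $\mathbb Q[G]$-modules. ∎

Put $\Gamma=\pi_0\mathcal C$ and $\Lambda_0(X,n)=\Gamma^{gp}\otimes\mathbb Q$.

**Proposition 3.2.** *There are canonical isomorphisms $H_i^W(Z)\cong\Lambda_i(X,n)$.*

*Proof.* The ring $H_*^W(\mathcal C)$ is graded by $\Gamma$, and $H_0^W(\mathcal C)=\mathbb Q[\Gamma]$. Therefore
$$H_*^W(\mathcal C)[\Gamma^{-1}]=\mathbb Q[\Gamma^{gp}]\otimes B_*(X,n).$$
By the Hopf–Leray theorem [MM], the connected commutative Hopf algebra $B_*(X,n)$ is a free graded commutative algebra on its indecomposables.

Since $W$ is monoidal, there are multiplicative bar spectral sequences
$$\operatorname{Tor}^{H_*^W(B^m\mathcal C)}(\mathbb Q,\mathbb Q)\Rightarrow H_*^W(B^{m+1}\mathcal C),$$
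where $B^0\mathcal C=\mathcal C$. For $m=0$, inverting $\Gamma$ does not change the Tor groups. They thus form the free graded commutative algebra on $\Lambda_*[1]$. The generators have filtration one, so the spectral sequence degenerates and $H_*^W(B^1\mathcal C)$ is free on $\Lambda_*[1]$.

By induction, $H_*^W(B^m\mathcal C)$ is free on $\Lambda_*[m]$. Hence $H_i^W(K^{(m)})=\Lambda_i$ for $i<m$. Finally, $W$ preserves connectivity, so Lemma 3.1 gives $H_i^W(K^{(m)})=H_i^W(Z)$ for $i<m$. ∎

We define $\lambda_i$ to be $\pi:H_i(Z)\to H_i^W(Z)$, using (1) and Proposition 3.2.

**Theorem 3.3.** *If $CH_0(T,i)=0$ for $0<i\le r$ and all smooth projective $T$, then $\lambda_i$ is bijective for $i\le r$ and surjective for $i=r+1$.*

*Proof.* Take $m>r+1$. By Lemma 3.1, the map $K^{(m)}\to Z$ induces isomorphisms on $H_i$ and $H_i^W$ for $i\le r+1$. Now apply Lemma 2.1. ∎

This proves Theorem 1.1 b), and it reduces part a) to Theorem 1.2.

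## 4. The case $n=0$

By a transfer argument it suffices to prove Theorem 1.2 over $k$. The niveau spectral sequence identifies $CH_0(X,1)$ with the homology of
$$\bigoplus_{x\in X_{(2)}}K_2(k(x))_{\mathbb Q}\to\bigoplus_{x\in X_{(1)}}k(x)^\times_{\mathbb Q}\to\bigoplus_{x\in X_{(0)}}\mathbb Q.$$

**Lemma 4.1.** *It suffices to show that $\xi=\sum(C_j,f_j)$ vanishes in $CH_0(S,1)$ whenever $S$ is a smooth projective surface, the $C_j\subset S$ are smooth curves, and $\sum\operatorname{div}f_j=0$.*

*Proof.* Represent a multiple of a class on $X$ by functions on the normalizations of finitely many curves. For each point $x\in X$ lying under their zeros and poles, attach a copy of $\mathbb P^1$ transversally to all zeros and poles over $x$, at distinct points of $\mathbb P^1$. The orders of these zeros and poles add up to zero, so a function on $\mathbb P^1$ cancels them.

The class thus comes from a nodal curve $Y\to X$ with smooth components. Embed $Y$ in $X\times\mathbb P^a$. Since $Y$ is a reduced curve of embedding dimension at most two, it lies on a smooth complete intersection surface [AK]. ∎

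Fix $S$ and $\xi$ as in the lemma, with $S$ connected. Choose a very ample line bundle $L$ on whose sections every subscheme of length at most $6$ imposes independent conditions. For each $j$, choose $a_j>0$ and a smooth irreducible curve $C_j'\ne C_j$ in $|a_jL-C_j|$ missing the support of $\operatorname{div}f_j$.

Let $\mathbb F_Q$ run through the finite fields over which all these data, including the zeros and poles of the $f_j$, are defined. "Rational" will mean defined over $\mathbb F_Q$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $Q\to\infty$ and are uniform in the remaining choices.

Let $N$ be the number of rational members of $|L|$, and let $P$ be the set of those that are smooth. For a set $B$ of at most two rational points, let $P_B\subset P$ consist of the members containing $B$. By Bertini's theorem, $|P_B|=(1+o(1))NQ^{-|B|}$.

**Lemma 4.2.** *Let $D\subset S$ be the union of one or two distinct smooth irreducible curves $D_j$, defined over $\mathbb F_Q$ and of bounded degrees $e_j=L\cdot D_j$. Put $r_j=|B\cap D_j|$. The number of $G\in P_B$ meeting each $D_j$ transversally in rational points is*
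$$NQ^{-|B|}\Big(\prod_j\frac1{(e_j-r_j)!}+o(1)\Big).$$
*The same estimate holds if $G$ is required to avoid the singular points of $D$ outside $B$.*

*Proof.* In the linear system of curves through $B$, let $U$ be the open set of smooth members that are transversal to each $D_j$ and avoid the other singular points of $D$. The points of $(G\cap D_j)\setminus B$ form an étale cover of $U$ of degree $e_j-r_j$. We claim that the joint geometric monodromy group of these covers is the product of the symmetric groups.

The triples $(G,y,y')$ with $y\ne y'$ in $(G\cap D_j)\setminus B$ form an open subset of a projective bundle over an open subset of $D_j^2$. So the action on the $j$th cover is doubly transitive.

Next fix a general point $y\in D_j$. By the choice of $L$, a general curve $G$ through $B$ tangent to $D_j$ at $y$ has contact two at $y$, is transversal to the components of $D$ elsewhere, and avoids the other singular points. Over the strict henselization of the linear system at $G$, the residual intersections split into sections and one piece of degree two. This piece is irreducible, because the incidence variety is smooth. Hence the monodromy group contains a transposition of the $j$th cover that acts trivially on the other cover. This proves the claim.

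The cover of $U$ parametrizing orderings of the residual points on each $D_j$ is therefore geometrically irreducible. These covers form a bounded family, so the Lang–Weil estimate [LW] applies uniformly. Each rational $G\in U$ of the required kind has $\prod(e_j-r_j)!$ rational preimages, and the others have none. The complement of $U$ contributes $O(NQ^{-|B|-1})$. ∎

Put $e=L^2$ and $p_r=1/(e-r)!$. For $H,G\in P$, write $H\sim G$ if they meet transversally in $e$ rational points. The next lemma is the usual passage from codegrees to eigenvalues for quasi-random graphs [CGW].

**Lemma 4.3.** *Let $|B|=r\in\{1,2\}$. For real functions $\alpha,\beta$ on $P_B$,*
$$\sum_{H\sim G}\alpha(H)\beta(G)=p_r\Big(\sum\alpha\Big)\Big(\sum\beta\Big)+o(NQ^{-r})\,\|\alpha\|_2\|\beta\|_2 .$$

*Proof.* Let $A$ be the symmetric matrix $(1_{H\sim G}-p_r)$ indexed by $P_B$. Lemma 4.2, applied to $H$, $H'$ and $H\cup H'$, shows that the off-diagonal entries of $A^2$ are $o(|P_B|)$. The diagonal entries are at most $|P_B|$. Hence $\|A\|^2=\|A^2\|=o(|P_B|^2)$. ∎

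*Proof of Theorem 1.2.* We use an $L^2$ argument in the spirit of Garland's method [Ga].

Since $k^\times$ is torsion, the divisor map embeds $\bigoplus_Ck(C)^\times_{\mathbb Q}$ into $\bigoplus_C\operatorname{Div}(\tilde C)_{\mathbb Q}$. Here $C$ runs through the integral curves on $S$, and $\tilde C$ is the normalization. If $\xi\neq0$, there is a linear form $\phi$ on the latter space that kills all tame symbols and has $\phi(\xi)\ne0$. We view it as a function $\phi(C,x)$ of a curve $C$ and a point $x\in\tilde C$.

Two kinds of modification affect neither of these properties. We may add to $\phi$ a function of $C$, or a function of the image of $x$ in $S$.

For distinct integral curves put
$$b(C,C')=\phi(C,C'|_{\tilde C})-\phi(C',C|_{\tilde C'}),$$
and extend bilinearly. The formula for the tame symbol gives
$$b(\operatorname{div}f,\operatorname{div}g)=0\tag{2}$$
whenever the two divisors have no common component.

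*Step 1: normalization.* Choose distinct smooth members $H_0,H_1$ of $|L|$ that are not rational. Applying (2) to $H-H_0$ and $G-H_1$ gives functions $u,v$ with $b(H,G)=u(H)+v(G)$ for all distinct $H,G\in P$. Since $b$ is antisymmetric and $|P|\geq3$, we have $v=-u$. After subtracting $u(H)/e$ from $\phi(H,\cdot)$, we may assume
$$b(H,G)=0\qquad(H\ne G\text{ in }P).\tag{3}$$
Subtracting a function of $x$ does not change $b$, so we may also assume
$$\sum_{H\in P_{\{x\}}}\phi(H,x)=0\qquad(x\in S(\mathbb F_Q)).\tag{4}$$

*Step 2: for large $Q$, we have $\phi(H,x)=0$ for all $H\in P$ and $x\in H(\mathbb F_Q)$.* Let $\Phi$ be the sum of the squares of these values. For $H\sim G$, put $s(H,G)=\sum_{x\in H\cap G}\phi(H,x)$. By (3) we have $s(H,G)=s(G,H)$, hence
$$\sum_{H\sim G}s(H,G)^2=\sum_{H\sim G}s(H,G)\,s(G,H).\tag{5}$$
We expand both sides as sums over pairs of rational points $x,y$.

On the left, Lemma 4.2 shows that the terms with $x=y$ contribute $(p_1+o(1))NQ^{-1}\Phi$. The terms with $x\ne y$ contribute
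$$p_2NQ^{-2}\Big(\sum_H\Big(\sum_x\phi(H,x)\Big)^2-\Phi\Big)+o(NQ^{-2})\sum_H\Big(\sum_x|\phi(H,x)|\Big)^2 .$$
Since $|H(\mathbb F_Q)|=O(Q)$, the Cauchy–Schwarz inequality bounds this below by $-o(NQ^{-1})\Phi$. So the left side of (5) is at least $(p_1-o(1))NQ^{-1}\Phi$.

On the right, we apply Lemma 4.3 with $B=\{x,y\}$. By (4), the terms with $x=y$ contribute $o(NQ^{-1})\Phi$. The others contribute
$$p_2\sum_{x\ne y}m(x,y)\,m(y,x)+o(NQ^{-1})\Phi,\qquad\text{where } m(x,y)=\sum_{H\in P_{\{x,y\}}}\phi(H,x).$$

To bound $m$, fix $x$, and let $V_x$ be the space of rational sections of $L$ vanishing at $x$. Define a function on $V_x$ by $\sigma\mapsto\phi(\operatorname{div}\sigma,x)$ when $\operatorname{div}\sigma\in P$, and by zero otherwise. Its sum is zero by (4). For rational $y\neq x$, the functions $1_{\sigma(y)=0}-Q^{-1}$ on $V_x$ are pairwise orthogonal, because three points impose independent conditions. Their squared norms are at most $|V_x|/Q$. Bessel's inequality gives
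$$\sum_{y\ne x}m(x,y)^2\le\frac{|V_x|}{Q(Q-1)}\sum_{H\in P_{\{x\}}}\phi(H,x)^2 .$$
As $|V_x|=O(N)$, it follows that $\sum_{x\ne y}m(x,y)^2=O(NQ^{-2})\Phi$. The right side of (5) is therefore $o(NQ^{-1})\Phi$, which forces $\Phi=0$.

*Step 3: for large $Q$, the function $\phi(C_j,\cdot)$ is constant on the rational points of $C_j\setminus C_j'$.* Let $D=C_j+C_j'$, and let $D^\circ$ be its set of smooth rational points. For $x\in D^\circ$, write $\phi(D,x)$ for the value on the component through $x$. Let $\mathcal G$ be the set of $G\in P$ meeting $D$ transversally in points of $D^\circ$. By Lemma 4.2, $|\mathcal G|$ is of order $N$.

Apply (2) to $D-a_jH$ and $G-G'$, where $G,G'\in\mathcal G$ and $H\in P$ is different from both. Together with (3), this shows that $b(D,G)$ is independent of $G\in\mathcal G$. By Step 2, it equals $\sum_{x\in G\cap D}\phi(D,x)$.

Let $\psi$ be the function on $D^\circ$ obtained from $\phi(D,\cdot)$ by subtracting its mean on each component, and put $\Psi=\sum\psi(x)^2$. Then $\sum_{x\in G\cap D}\psi(x)$ is again a constant $\kappa$. Summing over $G$ and using Lemma 4.2, whose main terms cancel on each component, we obtain
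$$|\mathcal G|\,\kappa=o(NQ^{-1})\sum|\psi(x)|,\qquad\text{hence}\qquad|\mathcal G|\,\kappa^2=o(NQ^{-1})\Psi .$$
On the other hand, expanding the square as on the left of (5) gives
$$|\mathcal G|\,\kappa^2=\sum_{G\in\mathcal G}\Big(\sum_{x\in G\cap D}\psi(x)\Big)^2\ge(c-o(1))NQ^{-1}\Psi$$
with $c>0$ independent of $Q$. Thus $\Psi=0$.

Each $\operatorname{div}f_j$ has degree zero and is supported on rational points of $C_j\setminus C_j'$. By Step 3 we get $\phi(\xi)=0$, a contradiction. ∎

This completes the proof of Theorem 1.1.

*Remark.* The analog of Theorem 1.1 a) fails over every other algebraically closed field $F$. Indeed, $CH_0(\mathbb P^1_F,1)=F^\times\otimes\mathbb Q$ is nonzero, whereas the Chow varieties of zero-cycles on $\mathbb P^1$ are projective spaces.

## 5. Parshin's conjecture

In degree one, the conjecture can be tested on a single variety and a single $n$.

**Proposition 5.1.** *For a smooth projective variety $X$ over $k$, an integer $n\ge0$ and a prime $\ell\ne p$, the following statements are equivalent:*

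*a) $CH_n(X,1)=0$.*

*b) Every class in $H_1^W(\mathcal C_\gamma)$ is killed by adding a suitable effective cycle.*

*c) The space $\operatorname{colim}_\gamma H_1(\mathcal C_\gamma,\mathbb Q_\ell)$ is pure of weight $-1$.*

*Proof.* The equivalence of a) and b) is Theorem 1.1 a). For projective $T$, the group $H_1(T,\mathbb Q_\ell)$ has weights $-1$ and $0$, and its weight zero quotient is $H_1^W(T)\otimes\mathbb Q_\ell$. Passing to the colimit gives the equivalence of b) and c). ∎

For all degrees, we consider the following statement.

**Conjecture $T(n)$.** *For every smooth projective variety $X$ over $k$, we have $B_i(X,n)=0$ for $i>0$.*

**Theorem 5.2.** *Assume $P(0)$. Then $P(n)$ holds for $n<0$, and $P(n)$ is equivalent to $T(n)$ for $n>0$. Hence Parshin's conjecture is equivalent to the conjunction of $P(0)$ and $T(n)$ for all $n>0$.*

*Proof.* For $n<0$, the group $CH_n(X,i)$ is a summand of $CH_0(X\times\mathbb P^{-n},i)$. For $n>0$, Theorem 1.1 b) identifies $CH_n(X,i)$ with $\Lambda_i(X,n)$. A connected graded algebra vanishes in positive degrees exactly when its indecomposables do. ∎

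Finally, we record some cases in which all of $K_1$ is torsion. The deduction is a standard use of the decomposition of the diagonal.

**Corollary 5.3.** *Let $X$ be a smooth projective variety over $k$ of dimension $d\le4$. Suppose that $CH_0(X_\Omega)$ is supported in dimension at most two, where $\Omega$ is a universal domain. Then $K_1(X)$ is torsion. This applies to all surfaces, uniruled threefolds and Fano fourfolds.*

*Proof.* For a smooth projective surface $Y$, the group $CH_n(Y,1)$ vanishes for all $n$. The case $n=0$ is Theorem 1.2. For $n=\pm1$ the group is generated by copies of $k^\times\otimes\mathbb Q=0$, and the remaining cases are trivial. It therefore suffices to show that the identity of $M(X)$ lies in the ideal $I$ of maps factoring through sums of Tate twists of motives of surfaces.

By [BS] and [dJ], the identity is congruent modulo $I$ to a map $\beta$ factoring through $M(D)(1)[2]$, with $D$ smooth and projective of dimension $d-1$. The transpose $\beta^t$ factors through $M(D)$, and the identity is congruent to $\beta\circ\beta^t$. This composite factors through a morphism $M(D)\to M(D)(1)[2]$, that is, a cycle of dimension $d-2\le2$ on $D\times D$. Passing to alterations of its components shows that it lies in $I$. ∎
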